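\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.\ }}{\hfill\rule{1.5ex}{1.5ex}\par\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\varsigma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\wh}{\widehat}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}

\begin{document}
\title{The severity of Braess's paradox for the spectral gap\\ and the Lov\'asz number of random graphs}
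\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deleting an edge can increase the spectral gap of the normalized Laplacian. We ask how much can be gained in an Erd\H{o}s-R\'enyi graph $G(n,p)$ when all edges may be weakened or deleted at once. For every fixed $p\in(0,1)$ we show that the least second eigenvalue of a reweighted walk with uniform stationary distribution is $(\tau(p)+o(1))/\sqrt n$. The constant $\tau(p)$ is explicit and is strictly smaller than that of the simple random walk; for $p=1/2$ it is about $1.007$, against $2$. Deleting edges, with no reweighting, already gains a constant factor. The proofs rest on a construction of matrices whose entries and spectrum are controlled simultaneously. The same construction determines the leading constants of the Lov\'asz number and of the vector chromatic number of $G(n,p)$, for every fixed $p$.
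\end{abstract}

\section{Introduction}

The spectral gap of the normalized Laplacian measures how quickly a random walk forgets where it started. It is not monotone in the edge set, in analogy with Braess's paradox for traffic~\cite{Braess}. Prompted by a conjecture of Chung, Eldan, R\'acz and Schramm~\cite{ERS} showed that this is common in $G(n,p)$: adding a random edge lowers the gap with probability at least $1/8-o(1)$. Rudelson~\cite{Rud} raised the bound to $1/2-o(1)$, and Bodirsky, Ciardo and Kang~\cite{BCK} recently studied the analogous question for Kemeny's constant. These results concern the sign of the effect of one edge.

For traffic networks the main question has been the size of the effect: by what factor can a network be improved by closing a set of roads~\cite{Rough}? Valiant and Roughgarden~\cite{VR} proved that in a natural random model the factor is bounded away from $1$; see also~\cite{CY}.

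Our first objective is to answer this question for the spectral gap. We find the exact gain available from weakening edges, and we show that deletions alone give a constant factor. Optimizing over edge weights is a semidefinite program, closely related to the one that defines the Lov\'asz number. Determining the Lov\'asz number of $G(n,p)$ is our second objective.

\subsection{The severity of the paradox and our related results}

A \emph{weighting} of a graph $G$ on $[n]$ is a symmetric nonnegative matrix $w$ with positive row sums whose off-diagonal entries vanish outside the edges of $G$. It defines a reversible walk with stationary distribution $\pi\propto w\one$. Let $D$ be the diagonal matrix of row sums, and let $\nu(w)$ be the second largest eigenvalue of $D^{-1/2}wD^{-1/2}$. The spectral gap is $1-\nu(w)$. We write $\nu(G)$ when $w$ is the adjacency matrix.

Throughout, $p\in(0,1)$ is fixed and $q=1-p$. By~\cite{FK} and the concentration of the degrees,
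\begin{equation}\label{eq:base}
\sqrt n\,\nu(G(n,p))\to 2\sqrt{q/p}\qquad\text{in probability.}
\end{equation}
Let $\nu_*(G)$ be the infimum of $\nu(w)$ over weightings with uniform $\pi$. This is the spectral gap version of the fastest mixing Markov chain problem of Boyd, Diaconis and Xiao~\cite{BDX}; see~\cite{Roch,OZ} for bounds on general graphs.

\begin{question}
Is $\nu_*(G(n,p))$ smaller than $\nu(G(n,p))$ by a constant factor, and if so, by which factor?
\end{question}

The answer involves both the semicircle law and the normal law. Let $x$ have the semicircle law on $[-2,2]$, and let $\zeta$ be standard normal with distribution function $\Phi$. For $\theta\in(-2,2)$ and $\beta>0$ put
\[
m_+=\E(x-\theta)_+,\quad m_-=\E(\theta-x)_+,\quad k(\theta)=\E[x(x-\theta)_+],\quad \mu_+=p\,\E(\zeta+\beta)_+,\quad \mu_-=\beta-\mu_+ .
\]
The function $k(\theta)$ decreases continuously from $1$ to $0$. In Appendix~\ref{app} we check that the system
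\begin{equation}\label{eq:system}
k:=k(\theta)=p\,\Phi(\beta),\qquad (K-m_+m_-)(K+\mu_+\mu_-)=K^2,\qquad\text{where }K:=k(1-k),
\end{equation}
has a solution, and that $\mu_->0$ at every solution. Define
\begin{equation}\label{eq:tau}
\tau(p)=\sqrt{\frac{k}{1-k}\cdot\frac{m_-\,\mu_-}{m_+\,\mu_+}}\;.
\end{equation}
Our main result shows in particular that this number does not depend on the solution chosen.

\begin{theorem}\label{thm:main}
For every fixed $p\in(0,1)$ we have $\sqrt n\,\nu_*(G(n,p))\to\tau(p)$ in probability, and $\tau(p)<2\sqrt{q/p}$. The limit is the same if the infimum is taken over all weightings with $\max_i\pi_i\le n^{-2/3}$.
\end{theorem}

For $p=1/2$, solving~\eqref{eq:system} numerically gives $\beta\approx1.60$ and $\tau\approx1.007$. Thus reweighting nearly halves the second eigenvalue. The next result is the spectral counterpart of the theorem of Valiant and Roughgarden.

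\begin{theorem}\label{thm:delete}
For every fixed $p\in(0,1)$ there is $c>0$ such that, asymptotically almost surely, $G=G(n,p)$ has a spanning subgraph $G'$ with $\nu(G')\le(1-c)\,\nu(G)$. All degrees of $G'$ are $(b+o(1))n$ for some constant $b>0$.
\end{theorem}

\begin{remark}
We do not determine the best constant in Theorem~\ref{thm:delete}. Theorem~\ref{thm:main} bounds it: every spanning subgraph with at least $n^{5/3}$ edges and no isolated vertex has $\nu\ge(\tau(p)-o(1))/\sqrt n$.
\end{remark}

\begin{remark}
Some restriction on $\pi$ is needed in Theorem~\ref{thm:main}. Giving the levels of a breadth-first spanning tree rapidly decreasing weights makes $\nu$ arbitrarily small.
\end{remark}

\subsection{The Lov\'asz number and vector colorings}

The \emph{Lov\'asz number} $\vartheta(G)$ is the least possible top eigenvalue of a symmetric matrix whose entries equal $1$ on the diagonal and on the non-edges of $G$~\cite{Lov}. The \emph{vector chromatic number} $\chi_{\rm vec}(G)$ is the least $\chi$ for which there are unit vectors $y_i$ with $\langle y_i,y_j\rangle\le-1/(\chi-1)$ on all edges~\cite{KMS}. These are the basic semidefinite relaxations of the independence number and of the chromatic number.

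In 1982 Juh\'asz~\cite{Juh} proved that $\vartheta(G(n,p))/\sqrt{nq/p}$ lies asymptotically between $1/2$ and $2$. Coja-Oghlan~\cite{CO} proved concentration and found the order of magnitude for sparse graphs. For large constant average degree, Banks and Trevisan~\cite{BT} found the leading constant of $\chi_{\rm vec}$. For $p=1/2$ it has long been expected that $\vartheta\sim\sqrt n$, and Feige and Grinberg~\cite{FG} gave heuristic evidence for an upper bound of $1.55\sqrt n$. We recall a recent announcement by Potechin and Xu of a proof for $p=1/2$, also based on graph matrices. We have not been able to check that reference, and we claim no priority for that case. We obtain the constant for all $p$, and we also handle the inequality constraints that define $\chi_{\rm vec}$.

\begin{theorem}\label{thm:theta}
Fix $p\in(0,1)$. Let $\theta$ solve $k(\theta)=p$, and put $\tau_0(p)=\sqrt{m_-/m_+}$ for this $\theta$. Then, in probability,
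\[
\frac{\vartheta(G(n,p))}{\sqrt n}\to\tau_0(p)\qquad\text{and}\qquad\frac{\chi_{\rm vec}(G(n,p))}{\sqrt n}\to\frac1{\tau(p)} .
\]
\end{theorem}

\begin{remark}
We have $\tau_0(1/2)=1$. Also $\tau_0(p)\sim2/\sqrt p$ as $p\to0$, and $\tau_0(p)\sim\sqrt q/2$ as $p\to1$. So each of Juh\'asz's bounds is attained at one end of the range.
\end{remark}

\subsection{Approach}

\subsubsection{Optimal weights}

An optimal weighting must meet conditions of two kinds. Its entries are nonnegative and vanish on non-edges, and its nontrivial eigenvalues lie below a threshold. A dual certificate meets similar conditions. We look for two matrices $S$ and $R$ such that $R$ is a spectral function of $S$, while $S$ is approximately an entrywise function of $R$ and of the graph. Every linear combination of $S$ and $R$ then has both a known spectrum and known entries. One combination gives the weighting and another gives the certificate. The system~\eqref{eq:system} says that both combinations meet their constraints.

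\subsubsection{Construction of the matrices}

We alternate a spectral function and an entrywise function, both with their constant and linear parts removed. A spectral step turns a matrix with semicircular spectrum into one with Gaussian entries, and an entrywise step does the converse. This scheme is modeled on orthogonal and vector approximate message passing~\cite{MP,RSF}. We analyze it with graph matrices~\cite{AMP}, in the spirit of the diagram expansions of~\cite{BLM,JP}. The appearance of the semicircle law after an entrywise nonlinearity is known for kernel matrices~\cite{CS}.

This analysis controls all but $o(n)$ eigenvalues, whereas a single outlier would spoil the result. We show that all outliers can be cancelled by changing every entry only slightly, using a thresholding estimate related to that of~\cite{DM}. We then realize this change with nonnegative weights on a small reserve of independent edges.

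\subsection{Further notation}

We write $\one$ for the all-ones vector, $J=\one\one^T$ and $J_0=J-I$. The symbols $\preceq$, $\circ$, $\|\cdot\|$ and $\|\cdot\|_F$ denote the semidefinite order, the entrywise product, the operator norm and the Frobenius norm. We abbreviate ``asymptotically almost surely'' to a.a.s.

For a random $n\times n$ matrix $M$ put $\wh M=M/\sqrt n$ and $\nn M=(n^{-2}\E\|M\|_F^2)^{1/2}$. The matrix $\Gamma$ is symmetric, with zero diagonal and independent standard normal entries above it. The variable $\gamma$ is standard normal and independent of $\zeta$. For symmetric $M$ we use two ways of applying a function:
\[
g\{M\}=\sqrt n\,g(\wh M),\qquad f[M,\Gamma]_{ij}=f(M_{ij},\Gamma_{ij})\quad(i\ne j),\qquad f[M,\Gamma]_{ii}=0 .
\]
The orthonormal polynomials for the normal law are $H_0,H_1,\dots$. Those for the semicircle law are $U_0,U_1,\dots$; they satisfy $xU_m=U_{m+1}+U_{m-1}$ and $U_m(2)=m+1$.

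\section{Preliminaries: tame random matrices}

We build everything from $\Gamma$, and we use the graph $\{ij:\Phi(\Gamma_{ij})\le p\}$ as a copy of $G(n,p)$.

\begin{definition}
A symmetric random matrix $M=M(\Gamma)$ is \emph{tame} if the map $\Gamma\mapsto M$ is Lipschitz in Frobenius norm, with a constant independent of $n$, and the law of $M$ is invariant under relabeling of $[n]$.
\end{definition}

If $g$ is $L$-Lipschitz, then $\|g\{M\}-g\{N\}\|_F\le L\|M-N\|_F$ for symmetric $M,N$. Hence every matrix obtained from $\Gamma$ by sums and by Lipschitz spectral and entrywise functions is tame.

\begin{lemma}\label{lem:tame}
If $M$ is tame, then $\E\|M-\E M\|^2=O(n)$. Moreover, a.a.s.\ $\|M-\E M\|=O(\sqrt n)$, all entries of $M-\E M$ are $O(\sqrt{\log n})$, and all its row sums are $O(\sqrt{n\log n})$.
\end{lemma}

\begin{proof}
For unit vectors $u,v$, the function $u^TMv$ of $\Gamma$ is $O(1)$-Lipschitz. Apply Gaussian concentration, with a union bound over a net of the sphere, over the entries, or over the rows.
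\end{proof}

We use three further known facts.
\begin{enumerate}
\item[(F1)] \cite{BvH} If $N$ is symmetric with independent centered entries bounded by $L$, then a.a.s.\ $\|N\|\le C\max_i(\sum_j\E N_{ij}^2)^{1/2}+CL\sqrt{\log n}$, where $C$ is universal.
\item[(F2)] \cite{Pis} If $F$ is a Lipschitz function of a standard Gaussian vector, then for all real $\lambda$ we have $\E e^{\lambda(F-\E F)}\le\E e^{\pi^2\lambda^2|\nabla F|^2/8}$.
\item[(F3)] \cite{Biane} Let $s,s''$ be free standard semicircular elements and let $h$ be continuous. For $z>\max_{[-2,2]}h$, the spectrum of $h(s)+as''$ lies in $(-\infty,\,z+a^2\,\E(z-h(x))^{-1}]$.
\end{enumerate}
A \emph{semicircular pair with covariance $\rho$} is a pair $s$, $s'=\rho s+\sqrt{1-\rho^2}\,s''$. It satisfies $\|s-s'\|=2\sqrt{2-2\rho}$. It is realized on the full Fock space by the sums of the creation and annihilation operators of two unit vectors with inner product $\rho$; see~\cite{NS}.

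\section{From the spectral gap to matrices with prescribed entries and spectrum}

In this section we reduce the theorems to one construction, Proposition~\ref{prop:engine}. The link is the following statement.

\begin{proposition}\label{prop:cert}
Fix $p\in(0,1)$, $\eps>0$ and a sign $\sg\in\{+1,-1\}$. For $G=G(n,p)$ the following symmetric matrices with zero diagonal exist a.a.s.
\begin{enumerate}
\item[(i)] A nonnegative $w$, supported on the edges, with $w\one=n\one$ and $\sg(w-J)\preceq(\tau+\eps)\sqrt n\,I$.
\item[(ii)] A real $w$, supported on the edges, with $w\one=n\one$ and $\sg(w-J)\preceq(\tau_0+\eps)\sqrt n\,I$.
\item[(iii)] A matrix $Y$ with $Y_{ij}\ge1$ on the edges, $\sg Y\succeq-(\tau^{-1}+\eps)\sqrt n\,I$ and $\|Y\|=O(\sqrt n)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) with $\sg=1$ gives $\nu_*\le(\tau+\eps)/\sqrt n$.

For the lower bound, take $Y$ from (iii) with $\sg=1$. Put $t=\tau^{-1}+\eps$ and $X=Y+t\sqrt n\,I\succeq0$. Let $w$ be any weighting with $\max_i\pi_i\le n^{-2/3}$, scaled so that $w\one=\pi$, and let $\nu=\nu(w)$. Then $w\preceq(1-\nu)\pi\pi^T+\nu\,\mathrm{diag}(\pi)$. Since $X_{ij}\ge1$ wherever $w_{ij}>0$, we get
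\[
1\le\Tr(Xw)\le(1-\nu)\,\pi^TX\pi+\nu t\sqrt n\le O(n^{1/2-2/3})+\nu t\sqrt n .
\]
So $\sqrt n\,\nu\ge(1-o(1))/t$. The inequality $\tau<2\sqrt{q/p}$ follows by applying this bound to the subgraph in Theorem~\ref{thm:delete} and using~\eqref{eq:base}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
We use $\sg=-1$. For $w$ as in (ii), the matrix $J-w$ is admissible in the definition of $\vartheta$, so $\vartheta(G)\le(\tau_0(p)+\eps)\sqrt n$. Likewise the complement satisfies $\vartheta(\bar G)\le(\tau_0(q)+\eps)\sqrt n$. By the symmetry of $x$, replacing $\theta$ by $-\theta$ replaces $k$ by $1-k$ and exchanges $m_+$ and $m_-$. Hence $\tau_0(p)\tau_0(q)=1$. The inequality $\vartheta(G)\vartheta(\bar G)\ge n$ of~\cite{Lov} now gives the matching lower bound.

For $Y$ as in (iii) and $t=\tau^{-1}+\eps$, the matrix $I-Y/(t\sqrt n)$ is the Gram matrix of unit vectors, and it shows that $\chi_{\rm vec}\le1+t\sqrt n$. Conversely, let $X$ be the Gram matrix of a vector $\chi$-coloring, and take $w$ from (i). Then
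\[
0\le\Tr\big(X(w-J+(\tau+\eps)\sqrt n\,I)\big)\le-\frac{n^2}{\chi-1}+(\tau+\eps)n^{3/2},
\]
so $\chi-1\ge\sqrt n/(\tau+\eps)$.
\end{proof}

We now describe the construction. A function $g(x)$ is \emph{normalized} if $\E g=\E[xg]=0$ and $\E g^2=1$. A function $f(\zeta,\gamma)$ is \emph{normalized} if $\E f=\E[\zeta f]=0$ and $\E f^2=1$. Expand
\[
g=\sum_{m\ge2}g_mU_m(x),\qquad f=\sum_{(m,\ell)\ne(0,0),(1,0)}f_{m\ell}H_m(\zeta)H_\ell(\gamma).
\]
Put $\cE(g)=\sum mg_m^2$ and $\cE(f)=\sum mf_{m\ell}^2=\E(\partial_\zeta f)^2$. Given also a normalized function $f_0$ of $\gamma$ alone, define
\begin{equation}\label{eq:rho}
\rho_0=\E[f_0f],\qquad\rho_{t+1}=\sum_{m,\ell}f_{m\ell}^2\Big(\sum_jg_j^2\rho_t^{\,j}\Big)^m .
\end{equation}

\begin{proposition}\label{prop:engine}
Let $f_0,f,g$ be normalized Lipschitz functions, and let $\psi=c_0+c_1\zeta+c_2f$. Fix $t\ge0$. Let $s,s'$ be a semicircular pair with covariance $\rho_t$, and let $\cI$ be the convex hull of the spectrum of $c_1g(s)+c_2s'$. There is a tame matrix $R$ with the following properties.
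\begin{enumerate}
\item[(a)] $\E\varphi(R_{12},\Gamma_{12})\to\E\varphi(\zeta,\gamma)$ for every Lipschitz function $\varphi$.
\item[(b)] For every $\eta>0$ there is a tame $\Delta$, with zero diagonal and entries bounded by $\eta$, such that a.a.s.\ all eigenvalues of $(\psi[R,\Gamma]-c_0J_0+\Delta)/\sqrt n$ are within $\eta$ of $\cI$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sec:construct}. Since $1-\rho^m\le m(1-\rho)$ on $[-1,1]$, the recursion~\eqref{eq:rho} gives $1-\rho_{t+1}\le\cE(f)\cE(g)(1-\rho_t)$. If $\cE(f)\cE(g)<1$, it follows that $\|s-s'\|\to0$ as $t\to\infty$. In that case, for any $\eps>0$ and all large $t$,
\begin{equation}\label{eq:range}
\cI\text{ lies within $\eps$ of the range of }c_2x+c_1g(x)\text{ on }[-2,2].
\end{equation}

The correction $\Delta$ is not supported on the edges. The next lemma moves it there.

\begin{lemma}\label{lem:sprinkle}
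In the setting of Proposition~\ref{prop:engine}, suppose that $\psi(\zeta,\gamma)=0$ whenever $\Phi(\gamma)>p_1$, for some $0<p_1<p$. Let $\eps>0$. There are a number $b$ with $|b-c_0|\le\eps$ and a coupling of $\Gamma$ with $G=G(n,p)$ such that a.a.s.\ some symmetric $w$, supported on the edges of $G$, satisfies:
\begin{itemize}
\item $0\le w_{ij}-\psi[R,\Gamma]_{ij}\le\eps$ for all $i,j$;
\item $w\one=bn\one$;
\item all eigenvalues of $(w-bJ)/\sqrt n$ are within $\eps$ of $\cI$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\kappa$ by $(1-p_1)(1-\kappa)=1-p$. Let $G$ be the union of $\{ij:\Phi(\Gamma_{ij})\le p_1\}$ and an independent copy of $G(n,\kappa)$, with adjacency matrix $A'$ and degree matrix $D'$. Take $\eta$ much smaller than $\kappa\eps$, take $\Delta$ from Proposition~\ref{prop:engine}, and put $b=c_0+2\eta$ and
\[
w'=\psi[R,\Gamma]+\kappa^{-1}A'\circ(\Delta+2\eta J_0).
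\]
On the edges of $A'$ the added weights lie in $[\eta/\kappa,3\eta/\kappa]$. We have $w'=bJ_0+Z+N$, where
\[
Z=\psi[R,\Gamma]-c_0J_0+\Delta,\qquad N=\kappa^{-1}(A'-\kappa J_0)\circ(\Delta+2\eta J_0).
\]
Given $\Gamma$, the entries of $N$ are independent, centered and bounded by $3\eta/\kappa$. So a.a.s.\ $\|\wh N\|=O(\eta/\kappa)$ by (F1), and the row sums of $N$ are $O(\sqrt{n\log n})$. The matrix $Z$ is tame and has norm $O(\sqrt n)$. Its average row sum is therefore $O(\sqrt n)$, and by Lemma~\ref{lem:tame} all its row sums are $O(\sqrt{n\log n})$.

It remains to equalize the row sums. Let $e=bn\one-w'\one$, so that $\|e\|_\infty=O(\sqrt{n\log n})$. A.a.s.\ $D'=(\kappa+o(1))nI$ and $\|A'-\kappa J\|=O(\sqrt n)$, so $D'+A'\succeq\kappa nI/2$. The solution of $(D'+A')y=e$ thus has $\|y\|_2=O(\sqrt{\log n})$. The identity $D'y=e-A'y$ then gives $\|y\|_\infty=O(\sqrt{\log n/n})$.

Put $w_{ij}=w'_{ij}+A'_{ij}(y_i+y_j)$. Then $w\one=bn\one$, and the entrywise bounds hold for large $n$. For a unit vector $z\perp\one$ we have $|z^T(w-w')z|\le2\|y\|_\infty\|A'z\|=o(\sqrt n)$. This controls the eigenvalues on $\one^\perp$. The remaining eigenvalue of $w-bJ$ is $0$, and $0\in\cI$ because $c_1g(s)+c_2s'$ has trace zero.
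\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cert}]
Let $(\theta,\beta)$ solve~\eqref{eq:system}, and let $u(\zeta,\gamma)=1\{\Phi(\gamma)\le p\}(\zeta+\beta)_+$. The calculation in Appendix~\ref{app} gives normalized functions $g_*,f_*$ and positive numbers $\sigma,\ts$ with
\begin{gather}
(x-\theta)_+=m_++kx+\sigma g_*(x),\qquad u=\mu_++k\zeta+\ts f_*,\label{eq:dec}\\
\sigma\ts=k(1-k),\qquad\cE(f_*)\cE(g_*)<1,\qquad\frac{km_-}{\sigma}=\mu_+\tau,\qquad\frac{(1-k)m_+}{\sigma}=\frac{\mu_-}{\tau}.\label{eq:ids}
\end{gather}
Take $f_0(\gamma)=\gamma$ and $g(x)=-\sg g_*(\sg x)$, so that $\cE(g)=\cE(g_*)$. Since $m_-=m_++\theta$, we obtain
\begin{align}
\sg\big(\ts x+kg(x)\big)&=\frac k\sigma\big(\min(\sg x,\theta)+m_+\big)\le\mu_+\tau,\label{eq:primal}\\
\sg\big(\ts x-(1-k)g(x)\big)&=\frac{1-k}\sigma\big((\sg x-\theta)_+-m_+\big)\ge-\frac{\mu_-}\tau .\label{eq:dual}
\end{align}
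The function $u$ is not Lipschitz, so we approximate it. Write $[z]_B$ for the point of $[-B,B]$ nearest to $z$. Let $a_B:\R\to[0,1]$ be Lipschitz functions that converge a.e.\ to $1\{\Phi(\gamma)\le p\}$ as $B\to\infty$.

\emph{Part (i).} Choose $a_B$ to vanish when $\Phi(\gamma)>p-1/B$, and let $\psi=a_B(\gamma)[(\zeta+\beta)_+]_B\ge0$. Write $\psi=c_0+c_1\zeta+c_2f$ with $f$ normalized and $c_2>0$. As $B\to\infty$ we have $\psi\to u$ and $\partial_\zeta\psi\to\partial_\zeta u$ in $L^2$. Hence $(c_0,c_1,c_2)\to(\mu_+,k,\ts)$ and $\cE(f)\to\cE(f_*)$.

Take $B$ large, so that $\cE(f)\cE(g)<1$, and then take $t$ large. By~\eqref{eq:range} and~\eqref{eq:primal}, the maximum of $\sg\cI$ is at most $\mu_+\tau$ plus an arbitrarily small error. Apply Lemma~\ref{lem:sprinkle} and divide $w$ by $b$.

\emph{Part (ii).} Use instead $u=1\{\Phi(\gamma)\le p\}(\zeta+\beta)$, with $k=k(\theta)=p$, $\mu_+=p\beta$ and $\mu_-=q\beta$. By Appendix~\ref{app}, \eqref{eq:dec} and~\eqref{eq:ids} hold for a suitable $\beta$, with $\tau_0$ in place of $\tau$. Repeat the proof of (i) with $\psi=a_B(\gamma)[\zeta+\beta]_B$.

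\emph{Part (iii).} Let $G=\{ij:\Phi(\Gamma_{ij})\le p\}$. Choose $a_B$ to equal $1$ when $\Phi(\gamma)\le p$, and let
\[
\psi=\mu_-+a_B(\gamma)[(\zeta+\beta)_+]_B-[\zeta+\beta]_B .
\]
Then $\psi\ge\mu_-$ when $\Phi(\gamma)\le p$. As $B\to\infty$, the function $\psi$ converges in $L^2$, together with its $\zeta$-derivative, to
\[
\mu_-+u-\zeta-\beta=-(1-k)\zeta+\ts f_* .
\]
In particular $c_0\to0$. Take $B$ and then $t$ large. By~\eqref{eq:range} and~\eqref{eq:dual}, the minimum of $\sg\cI$ is at least $-\mu_-/\tau$ minus an arbitrarily small error. For small $\eta$, Proposition~\ref{prop:engine} shows that
\[
Y=\frac{\psi[R,\Gamma]-c_0J_0+\Delta}{\mu_--|c_0|-\eta}
\]
has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delete}]
One step of the construction suffices, so we take $t=0$. Fix $m\ge2$ with $m+1>2\sqrt{\pi/(pq)}$. Let $g=U_m$ on $[-2,2]$, extended by constants. For small $\delta>0$ consider
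\[
u=1\{\Phi(\gamma)\le p-\delta\Phi(\zeta)\},\qquad f_0=\frac{1\{\Phi(\gamma)\le p\}-p}{\sqrt{pq}} .
\]
Then $\E u=p':=p-\delta/2$, $\E[u\zeta]=-\delta/(2\sqrt\pi)$ and $\E[uf_0]=p'\sqrt{q/p}$. Let $a$ be the $L^2$ distance from $u$ to the span of $1,\zeta,f_0$. Comparing $u$ with $1\{\Phi(\gamma)\le p\}$ gives $a^2\le\delta/2$. For these functions, the operator in Proposition~\ref{prop:engine} is
\[
h(s)+as'',\qquad\text{where}\quad h(x)=p'\sqrt{q/p}\,x-\frac{\delta}{2\sqrt\pi}\,g(x).
\]
If $\delta$ is small, then $h'\ge\sqrt{pq}/2$ on $[-2,2]$. Since $\E(2-x)^{-1}=1$, letting $z\downarrow h(2)$ in (F3) bounds the top of the spectrum by
\[
2p'\sqrt{q/p}-\frac{\delta(m+1)}{2\sqrt\pi}+\frac{\delta}{\sqrt{pq}}<2p'\sqrt{q/p}.
\]

Now replace $f_0$ by a normalized Lipschitz function. Replace $u$ by a Lipschitz function $\psi$ that takes values in $[0,1-\eps]$ and vanishes when $\Phi(\gamma)>p-\eps$. We can arrange that both converge to the original functions in $L^2$ as $\eps\to0$. The coefficients of $s$, $g(s)$ and $s''$ then converge, so the operator converges in norm. Lemma~\ref{lem:sprinkle} gives weights $w_{ij}\in[0,1]$ with row sums $bn$ whose eigenvalues on $\one^\perp$ are at most $(2-c')b\sqrt{nq/p}$. Here $c'>0$ does not depend on the small number $\eps$.

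Form $G'$ by keeping each edge $ij$ independently with probability $w_{ij}$. By Proposition~\ref{prop:engine}(a) and Lemma~\ref{lem:tame}, a.a.s.
\[
\max_i\frac1n\sum_jw_{ij}(1-w_{ij})\le\E[\psi(1-\psi)]+\eps+o(1).
\]
The right side is arbitrarily small when $\eps$ is small. By (F1), so is $\|A_{G'}-w\|/\sqrt n$. All degrees of $G'$ are $(b+o(1))n$. The Courant-Fischer theorem now gives
\[
\nu(G')\le\max_{z\perp\one}\frac{z^TA_{G'}z}{z^TD_{G'}z}\le\Big(2-\frac{c'}2\Big)\sqrt{\frac q{pn}},
\]
and we conclude by~\eqref{eq:base}.
\end{proof}

\section{Construction of the matrices}\label{sec:construct}

In this section we prove Proposition~\ref{prop:engine}. The matrix $R$ is $R_t$ in the iteration
\begin{equation}\label{eq:iter}
S_0=f_0[\Gamma],\qquad R_t=g\{S_t\},\qquad S_{t+1}=f[R_t,\Gamma].
\end{equation}
We first collect two auxiliary results. The first lets us compute with~\eqref{eq:iter} when the functions are polynomials. The second removes outlying eigenvalues.

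\subsection{Product rules for graph matrices}

A \emph{diagram} $\alpha$ is a finite simple graph with two distinct \emph{terminals}, left and right, and with edge labels $\ell(e)\ge1$. The other vertices are called \emph{inner}. None of them is isolated, and $|\alpha|$ denotes their number. The graph matrix $M_\alpha$ has zero diagonal and entries
\[
M_\alpha(i,j)=n^{-|\alpha|/2}\sum_\phi\prod_{e\in\alpha}H_{\ell(e)}(\Gamma_{\phi(e)}),\qquad i\ne j,
\]
where $\phi$ ranges over the injections of the vertices into $[n]$ that send the terminals to $i$ and $j$. By orthonormality,
\[
\E\,M_\alpha(1,2)M_\beta(1,2)\to\langle\alpha,\beta\rangle,
\]
where $\langle\alpha,\beta\rangle$ is the number of label-preserving isomorphisms from $\alpha$ to $\beta$ that fix each terminal. In particular $\nn{M_\alpha}=O(1)$. Exchanging the terminals gives the diagram $\alpha^T$.

A \emph{crossing} is a simple path between the terminals. A diagram is \emph{admissible} if each of its vertices lies on a crossing. An admissible diagram is a \emph{chain} if some inner vertex lies on every crossing, and a \emph{block} otherwise.

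The series composition $\alpha\beta$ glues the right terminal of $\alpha$ to the left terminal of $\beta$. The parallel composition $\alpha\parallel\beta$ glues the left terminals together and the right terminals together. We use the following immediate facts.
\begin{itemize}
\item The chains are the series compositions of two or more blocks, and this decomposition is unique.
\item The inner vertices of a chain form a connected set, and its terminals are not adjacent.
\item The single edge $e_\ell$ with label $\ell$ is a block. So is a parallel composition of two or more chains, and so is a parallel composition of $e_\ell$ with one or more chains.
\end{itemize}
We extend $M_\alpha$, the two compositions and $\langle\cdot,\cdot\rangle$ multilinearly to linear combinations of diagrams. The empty parallel composition has matrix $J_0$, and the empty series composition has matrix $\sqrt n\,I$.

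In this subsection all matrices have laws invariant under relabeling, and their entries are polynomials of bounded degree in $\Gamma$. We write $M\approx N$ if $\nn{M-N}\le n^{-1/2+o(1)}$.

\begin{lemma}\label{lem:stable}
The relation $\approx$ is preserved by the products $M\circ N$ (off the diagonal) and $MN/\sqrt n$, provided each factor is $\approx$ a linear combination of $\sqrt n\,I$ and matrices of admissible diagrams.
\end{lemma}

\begin{proof}
By Gaussian hypercontractivity, all moments of a polynomial of bounded degree are comparable. So the off-diagonal entries of $M_\alpha$ have bounded $L^d$ norms for every $d$, and those of a matrix $E\approx0$ have $L^d$ norms at most $n^{-1/2+o(1)}$. The claim for entrywise products follows from H\"older's inequality.

Similarly, all moments of $\|\wh E\|\le\|\wh E\|_F$ are at most $n^{o(1)}$. Since $\|MN\|_F\le\|M\|\|N\|_F$, it remains to prove the same bound for $\|\wh M_\alpha\|$ when $\alpha$ is admissible. It suffices to show that
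\[
\E\,\Tr(\wh M_\alpha\wh M_\alpha^T)^d=O(n)\qquad\text{for each fixed }d .
\]
We follow~\cite{AMP}. Color each index in $[n]$ by a uniformly random vertex of $\alpha$, and keep only those $\phi$ that send each vertex to an index of its own color. Up to a constant factor, $M_\alpha$ is the average of these restricted matrices. By Jensen's inequality we may therefore fix the coloring.

A term of the trace has nonzero mean only if every edge appears at least twice. Because of the coloring, an edge can only be repeated by another copy of the same edge of $\alpha$. Fix a crossing of length $r$. Its $2d$ copies form a closed walk that uses each edge at least twice, so they cover at most $dr+1$ indices. For each of the other $|\alpha|-r+1$ vertices of $\alpha$, every index is used at least twice, so its copies cover at most $d$ indices. There are thus $O(n^{d(|\alpha|+1)+1})$ terms, each with mean $O(n^{-d(|\alpha|+1)})$.
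\end{proof}

\begin{lemma}\label{lem:rules}
If $\alpha,\beta_1,\dots,\beta_m$ are chains and $\beta=\beta_1\parallel\dots\parallel\beta_m$, then
\begin{equation}\label{eq:par}
M_\alpha\circ M_\beta\approx M_{\alpha\parallel\beta}+\sum_{r=1}^m\langle\alpha,\beta_r\rangle\,M_{\beta\setminus\beta_r},
\end{equation}
where $\beta\setminus\beta_r$ is the parallel composition with $\beta_r$ omitted. If $\alpha,\beta_1,\dots,\beta_m$ are blocks, $m\ge1$ and $\beta=\beta_1\cdots\beta_m$, then
\begin{equation}\label{eq:ser}
\wh M_\alpha M_\beta\approx M_{\alpha\beta}+\langle\alpha^T,\beta_1\rangle\,M_{\beta_2\cdots\beta_m}.
\end{equation}
\end{lemma}

\begin{proof}
Expand the product, and group the terms according to which further vertices of $\alpha$ and $\beta$ receive the same index. We call such vertices \emph{merged}. On an edge that occurs in both diagrams, expand $H_\ell H_{\ell'}$ in the basis $(H_j)$. The constant term is $1\{\ell=\ell'\}$, and choosing it \emph{erases} the edge.

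Suppose that there are $r$ mergers and that $\iota$ inner vertices end up isolated. Summing over the indices of the isolated vertices shows that the off-diagonal contribution is a constant times
\[
n^{(\iota-r)/2}\,(1+O(1/n))\,M_{\alpha'}
\]
for some diagram $\alpha'$. Terms with $\iota<r$ are therefore $\approx0$. Note also that if a vertex becomes isolated, then all its edges occur in both diagrams, and so do all its neighbors.

\emph{Proof of~\eqref{eq:par}.} Only inner vertices can be merged, and only merged vertices can become isolated. So $\iota\le r$, with equality only if every merged vertex is isolated. In that case the set of merged vertices is closed under passing to inner neighbors, in both diagrams. The inner vertices of a chain are connected. Hence either nothing is merged, or the mergers form an isomorphism from $\alpha$ to one of the $\beta_r$ and all their edges are erased. These are the terms of~\eqref{eq:par}.

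\emph{Proof of~\eqref{eq:ser} off the diagonal.} Let $i\ne j$ be the outer terminals and let $v$ be the middle vertex, which we count as inner. Now $i$ may be merged with an inner vertex of $\beta$, and $j$ with an inner vertex of $\alpha$. Let $V$ be the set of merged inner vertices that become isolated, and call the other merged vertices \emph{survivors}. Then
\[
\iota-r=1\{v\text{ is isolated}\}-\#\{\text{survivors}\}.
\]

Suppose that $v$ is not isolated. Only terms with no survivors matter, and then all neighbors of $V$ lie in $V\cup\{v\}$. A crossing of $\alpha$ that starts from $i$ can therefore never enter $V$. Since $\alpha$ is admissible, $V$ is empty, and we get the term $M_{\alpha\beta}$.

Suppose that $v$ is isolated. On any crossing of $\alpha$ or of $\beta$ that starts from $v$, the first vertex outside $V\cup\{v\}$ is a survivor. So there is at least one survivor, and only terms with exactly one matter. That survivor lies on every crossing of $\alpha$ and on every crossing of $\beta$. As $\alpha$ is a block, the survivor is $i$, all inner vertices of $\alpha$ lie in $V$, and all edges of $\alpha$ are erased. In $\beta$ the survivor is an inner vertex, and the part of $\beta$ between $v$ and this vertex consists exactly of the erased edges. This part is a copy of the block $\alpha^T$, so it is $\beta_1$, and $m\ge2$. These terms sum to $\langle\alpha^T,\beta_1\rangle M_{\beta_2\cdots\beta_m}$.

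\emph{Proof of~\eqref{eq:ser} on the diagonal.} Now both outer terminals receive the index $i$, and only inner vertices can be merged. A term of $(\wh M_\alpha M_\beta)_{ii}$ has $L^2$ norm $O(n^{(\iota-r)/2})$, and $\iota-r\le1$. Equality holds only if $v$ and all merged vertices are isolated. By admissibility, the mergers then form an isomorphism from $\alpha^T$ to $\beta$ and every edge is erased. Therefore
\[
(\wh M_\alpha M_\beta)_{ii}=\sqrt n\,\langle\alpha^T,\beta\rangle+O_{L^2}(1).
\]
The inner product vanishes unless $m=1$, and a diagonal matrix with entries $O_{L^2}(1)$ is $\approx0$.
\end{proof}

\subsection{Removing outlying eigenvalues}

For a closed interval $\cI$, let $h_\cI(y)$ be $y$ minus the point of $\cI$ nearest to $y$. This function is $1$-Lipschitz.

\begin{lemma}\label{lem:outliers}
Let $Z$ be tame, and suppose that $\nn{h_\cI\{Z\}}\to0$. For every $\eta>0$ there is a tame $\Delta$, with zero diagonal and entries bounded by $\eta$, such that a.a.s.\ all eigenvalues of $\wh Z+\wh\Delta$ are within $\eta$ of $\cI$.
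\end{lemma}

\begin{proof}
Let $M=h_\cI\{Z\}$. This matrix is tame, and the spectrum of $\wh Z-\wh M$ lies in $\cI$. We have $\E M_{11}^2\le n\nn M^2=o(n)$, so by Lemma~\ref{lem:tame} the diagonal part of $M$ has norm $o(\sqrt n)$ a.a.s.

Write the off-diagonal part of $M$ as $T+N$, where $T$ is obtained by clipping each entry to $[-\eta/2,\eta/2]$. Since $\nn N\to0$, the entries of $\E N$ tend to zero. Put $\Delta=-T-\E N$ and $\bar N=N-\E N$. Then
\[
Z+\Delta=(Z-M)+\mathrm{diag}(M)+\bar N,
\]
so it suffices to show that $\|\bar N\|/\sqrt n\to0$ in probability.

Fix a large $B$. Split a unit vector as $u=u'+u''$, where $u'$ contains the entries of absolute value at most $B/\sqrt n$. Then $u''$ has at most $n/B^2$ nonzero entries, and
\[
|u^T\bar Nu|\le|u'^T\bar Nu'|+2\|\bar Nu''\| .
\]
We bound the two terms separately. The constants $C$ below do not depend on $B$.

\emph{Sparse vectors.} The matrix $\E\bar N^2$ commutes with all permutation matrices. Its eigenvalue on $\one^\perp$ is therefore at most $\E\|\bar N\|_F^2/(n-1)=o(n)$. Its eigenvalue on $\one$ is at most $Cn$, by Lemma~\ref{lem:tame}. If a unit vector $u$ has at most $n/B^2$ nonzero entries, then $\langle u,\one\rangle^2\le n/B^2$, and so
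\[
\E\|\bar Nu\|^2\le o(n)+Cn/B^2 .
\]
The function $\|\bar Nu\|$ of $\Gamma$ is $C$-Lipschitz. The union, over all supports, of $1/2$-nets of such vectors has size at most $\exp(CnB^{-2}\log B)$. By Gaussian concentration, a.a.s.\ $\|\bar Nu\|\le CB^{-1}\sqrt{n\log B}$ for all such $u$.

\emph{Flat vectors.} Fix $u$ with $\|u\|\le1$ and $\|u\|_\infty\le B/\sqrt n$, and let $F=u^TNu$. The entry $N_{ij}$ vanishes near $\Gamma$ unless $|M_{ij}|\ge\eta/2$, and there are at most $4\|M\|_F^2/\eta^2$ such entries. Hence
\[
|\nabla F|\le C\Big(\sum_{|M_{ij}|\ge\eta/2}u_i^2u_j^2\Big)^{1/2}\le\frac{CB^2\|M\|_F}{\eta n}.
\]
The function $\|M\|_F$ is $C$-Lipschitz with mean $o(n)$. So $\E\exp(L\|M\|_F^2/n)=e^{o(n)}$ for every fixed $L$. Applying (F2) with $\lambda=\pm L\sqrt n$ gives, for every fixed $L$,
\[
\mathbb P\big(|u^T\bar Nu|\ge\sqrt n/B\big)\le2e^{-Ln/B+o(n)} .
\]
The set of these vectors $u$ has a $1/B$-net of size at most $(3B)^n$. Take $L$ large, apply a union bound over the net, and use $\|\bar N\|\le C\sqrt n$ to pass to the whole set. We get that a.a.s.\ $|u^T\bar Nu|\le C\sqrt n/B$ for all such $u$.

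Altogether $\|\bar N\|\le CB^{-1}\sqrt{n\log B}$ a.a.s., and $B$ is arbitrary.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition~\ref{prop:engine}]

\smallskip\noindent
\textbf{Step 1:} Suppose first that $f_0,f,g$ are normalized polynomials. Let $\sS_0$ be the combination of single edges with $M_{\sS_0}=f_0[\Gamma]$, and define
\[
\sR_t=\sum_{m\ge2}g_m\sS_t^{\,m},\qquad\sS_{t+1}=\sum_{m,\ell}\frac{f_{m\ell}}{\sqrt{m!}}\;\sR_t^{\parallel m}\parallel e_\ell .
\]
Here $\sS^m$ and $\sR^{\parallel m}$ are series and parallel powers, and $e_0$ means that no edge is added. Because $g_0=g_1=0$ and $f_{00}=f_{10}=0$, induction shows that each $\sS_t$ is a combination of blocks and each $\sR_t$ is a combination of chains. Both are invariant under exchanging the terminals.

An isomorphism of chains matches their blocks in order. An isomorphism of parallel compositions permutes their chains and preserves the edge between the terminals. Therefore, for all $t,t'$,
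\[
\langle\sR_t,\sR_{t'}\rangle=\sum_mg_m^2\langle\sS_t,\sS_{t'}\rangle^m,\qquad\langle\sS_{t+1},\sS_{t'+1}\rangle=\sum_{m,\ell}f_{m\ell}^2\langle\sR_t,\sR_{t'}\rangle^m .
\]
So all $\sS_t$ and $\sR_t$ have norm $1$. Since $\langle\sS_0,\sS_1\rangle=\E[f_0f]$, we also get $\langle\sS_t,\sS_{t+1}\rangle=\rho_t$.

\smallskip\noindent
\textbf{Step 2:} Still for polynomials, we identify the iterates. By Lemma~\ref{lem:rules},
\[
\wh M_{\sS_t}M_{\sS_t^m}\approx M_{\sS_t^{m+1}}+M_{\sS_t^{m-1}},\qquad M_{\sR_t}\circ M_{\sR_t^{\parallel m}}\approx M_{\sR_t^{\parallel(m+1)}}+mM_{\sR_t^{\parallel(m-1)}} .
\]
These are the recurrences for $U_m$ and for the monic Hermite polynomials $\sqrt{m!}\,H_m$. Multiplying entrywise by $H_\ell(\Gamma_{ij})$ adds the edge $e_\ell$ exactly. By Lemma~\ref{lem:stable} and induction on $t$, the iterates~\eqref{eq:iter} satisfy
\[
S_t\approx M_{\sS_t},\qquad R_t\approx M_{\sR_t}.
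\]
We draw three conclusions.
\begin{enumerate}
\item The diagonal part of $R_t$ is $\approx0$.
\item The entry $M_\alpha(1,2)$ has mean zero if $\alpha$ has an edge. So $\E[H_m((R_t)_{12})H_\ell(\Gamma_{12})]\to0$ unless $m=\ell=0$. That is, $((R_t)_{12},\Gamma_{12})$ converges in moments to $(\zeta,\gamma)$.
\item By~\eqref{eq:ser}, multiplication by $\wh S_t$ acts on words in blocks as creation plus annihilation of $\sS_t$. Only the empty word has a nonzero trace. So the expected normalized traces of polynomials in $(\wh S_t,\wh S_{t+1})$ converge to those of a semicircular pair with covariance $\rho_t$.
\end{enumerate}
The limit laws in conclusions 2 and 3 are determined by their moments. Hence the convergence extends to continuous test functions of polynomial growth, applied to $((R_t)_{12},\Gamma_{12})$ or to the eigenvalues of $\wh S_t$ and of $c_1\wh R_t+c_2\wh S_{t+1}$.

\smallskip\noindent
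\textbf{Step 3:} Now let $f_0,f,g$ be Lipschitz, so that all $S_t$ and $R_t$ are tame. Truncate and renormalize their expansions to get normalized polynomials $f_0^{(d)},f^{(d)},g^{(d)}$ that converge to them in $L^2$. Let $S_t^{(d)},R_t^{(d)},\rho_t^{(d)}$ be the corresponding objects. Then $\rho_t^{(d)}\to\rho_t$ as $d\to\infty$.

If $L$ bounds the Lipschitz constants of $f$ and $g$, then Step 2 gives, as $n\to\infty$,
\begin{align*}
\nn{R_t-R_t^{(d)}}&\le L\,\nn{S_t-S_t^{(d)}}+\|g-g^{(d)}\|_{L^2}+o(1),\\
\nn{S_{t+1}-S_{t+1}^{(d)}}&\le L\,\nn{R_t-R_t^{(d)}}+\|f-f^{(d)}\|_{L^2}+o(1).
\end{align*}
By induction on $t$, both left sides tend to zero when $n\to\infty$ and then $d\to\infty$. Together with conclusion 2, this proves (a) for $R=R_t$.

\smallskip\noindent
\textbf{Step 4:} Let $Z=\psi[R_t,\Gamma]-c_0J_0$. This is the off-diagonal part of $c_1R_t+c_2S_{t+1}$. Put $Z^{(d)}=c_1R_t^{(d)}+c_2S_{t+1}^{(d)}$. By Step 3 and conclusion 1, $\nn{Z-Z^{(d)}}$ tends to zero in the same iterated limit.

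By conclusion 3, the expected spectral law of $\wh Z^{(d)}$ converges to the law of
\[
z^{(d)}=c_1g^{(d)}(s)+c_2\Big(\rho_t^{(d)}s+\sqrt{1-(\rho_t^{(d)})^2}\;s''\Big).
\]
As $d\to\infty$, the element $z^{(d)}$ converges in the $L^2$ norm of the trace to $z=c_1g(s)+c_2s'$. Since $h_\cI(z)=0$ and $h_\cI$ is $1$-Lipschitz,
\[
\limsup_{n\to\infty}\nn{h_\cI\{Z\}}\le\limsup_{n\to\infty}\nn{Z-Z^{(d)}}+\|z^{(d)}-z\|_{L^2}.
\]
Letting $d\to\infty$ shows that the left side is zero. Lemma~\ref{lem:outliers} now gives (b).
\end{proof}

\appendix
\section{Formulas for the constants}\label{app}

Here we verify~\eqref{eq:dec} and~\eqref{eq:ids}, and the existence of a solution of~\eqref{eq:system}.

\emph{The spectral side.} Let $\varphi(x)=(x-\theta)_+$. We have $m_-=m_++\theta$ and $\E\varphi^2=k-\theta m_+$, so $\varphi$ has variance $k-m_+m_-$. Removing its constant and linear parts gives the first formula in~\eqref{eq:dec}, with
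\[
\sigma^2=K-m_+m_- .
\]
This is positive because $\varphi$ is not affine on $[-2,2]$.

Let $y$ be an independent copy of $x$, and write $\partial\varphi=(\varphi(x)-\varphi(y))/(x-y)$. We have $\partial U_m=\sum_{i+j=m-1}U_i(x)U_j(y)$. So for a polynomial $\sum a_mU_m$, the difference quotient has mean $a_1$ and second moment $\sum ma_m^2$. Approximate $\varphi$ uniformly on $[-2,2]$ by polynomials with uniformly bounded derivatives. By dominated convergence and Fatou's lemma,
\[
\E\,\partial\varphi=k,\qquad k^2+\sigma^2\cE(g_*)\le\E(\partial\varphi)^2 .
\]
Now $0\le\partial\varphi\le1$, and both inequalities are strict when $x<\theta<y$. Hence $\E(\partial\varphi)^2<k$, which gives $\cE(g_*)<K/\sigma^2$.

\emph{The entrywise side.} For both choices of $u$ in the proof of Proposition~\ref{prop:cert}, the derivative $\partial_\zeta u$ is an indicator with mean $k$. Gaussian integration by parts gives $\E[\zeta u]=k$. Also $\E u=\mu_+$ and $u^2=u\cdot(\zeta+\beta)$, so $u$ has variance $k+\beta\mu_+-\mu_+^2=k+\mu_+\mu_-$. This gives the second formula in~\eqref{eq:dec}, with
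\[
\ts^2=K+\mu_+\mu_-,\qquad\cE(f_*)=\ts^{-2}\,\E(\partial_\zeta u-k)^2=K/\ts^2 .
\]

\emph{Solving the system.} The last equation in~\eqref{eq:system} says that $\sigma\ts=K$. For each $\beta\ge0$, the equation $k(\theta)=p\Phi(\beta)$ determines $\theta$ continuously. At $\beta=0$ we have $\mu_-<0$, so $\sigma\ts<K$. As $\beta\to\infty$, the number $\sigma$ tends to a positive limit while $\ts^2\sim pq\beta^2$. A solution therefore exists. At any solution $\sigma^2<K$ forces $\ts^2>K$, and so $\mu_->0$.

In the setting of Proposition~\ref{prop:cert}(ii), $\theta$ is fixed by $k(\theta)=p$ and $\ts^2=K(1+\beta^2)$. Since $\sigma^2<K$, there is again a $\beta>0$ with $\sigma\ts=K$.

\emph{The identities.} In both cases $\sigma\ts=K$ gives $\cE(f_*)\cE(g_*)<K^2/(\sigma\ts)^2=1$. It also gives
\[
\frac{km_-}{\sigma\mu_+}\cdot\frac{(1-k)m_+}{\sigma\mu_-}=\frac{K(K-\sigma^2)}{\sigma^2(\ts^2-K)}=1 .
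\]
The ratio of the two factors on the left is the expression under the square root in~\eqref{eq:tau}. So the factors equal $\tau$ and $1/\tau$, which completes the proof of~\eqref{eq:ids}. When $k=p$, $\mu_+=p\beta$ and $\mu_-=q\beta$, that expression reduces to $m_-/m_+=\tau_0^2$.

\end{document}
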